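\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\D{\mathbb D}
\newcommand\CP{\mathbb{CP}}
\newcommand\db{\bar\partial}

\begin{document}

\title{Boothby--Wang manifolds and the stable existence of $K$-contact structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A regular $K$-contact structure on a closed manifold of dimension $2n+1$ gives a free circle action whose orbit space is stably almost complex and whose Euler class has non-zero $n$-th power. We prove that, for simply-connected manifolds of dimension at least seven, these necessary conditions become sufficient after a connected sum with copies of $S^n\times S^{n+1}$. This decides the existence problem for regular $K$-contact structures up to stable diffeomorphism.

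As an application, every simply-connected connected sum of products of two spheres in these dimensions becomes $K$-contact after such a stabilization. Many of the resulting manifolds carry no Sasakian structure.
\end{abstract}
\maketitle

\section{Introduction}

A Sasakian manifold is transversally K\"ahler, whereas a $K$-contact manifold is only transversally symplectic. One measure of the difference is the Hard Lefschetz theorem of Cappelletti-Montano, De Nicola and Yudin \cite{CNY}. Lin \cite{Lin} showed that on a compact $K$-contact manifold this Lefschetz property is equivalent to the transverse one. He also used Boothby--Wang bundles to construct simply-connected $K$-contact manifolds without Sasakian structures in all odd dimensions $\geq 9$. Other simply-connected examples are found in \cite{HT,BFMT}, in dimension seven in \cite{MT}, and in dimension five in \cite{Mu,MR}.

These constructions start from a symplectic manifold or orbifold that one knows how to build, and then compute the topology of a circle bundle over it. The underlying question goes in the opposite direction: which smooth manifolds are $K$-contact? For contact structures the answer is purely homotopical \cite{BEM}. For $K$-contact structures the question is tied to the existence problem for closed symplectic manifolds, which is open in dimensions $\geq6$, c.f. \cite[Conj. 6.1]{El}. Gompf \cite{Go} realized all fundamental groups, and Fine and Panov \cite{FP} showed that every closed oriented manifold of even dimension is dominated by a symplectic one. Neither result prescribes a diffeomorphism type. Eliashberg and Murphy \cite{EM} do prescribe it, but their symplectic forms have a conical singularity with overtwisted link.

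In this paper we solve the problem for regular $K$-contact structures up to stabilization. By a {\bf stabilization} of a $(2n+1)$-manifold $M$ we mean a manifold $M\#\, r(S^n\times S^{n+1})$ with $r\geq0$. Our main result, Theorem \ref{main}, is the following.

\medskip
{\it Let $M$ be a closed simply-connected manifold of dimension $2n+1\geq7$. Suppose that $M$ has a free circle action whose orbit space is stably almost complex and whose Euler class $e$ satisfies $e^n\neq0$. Then infinitely many stabilizations of $M$ carry a regular $K$-contact structure.}
\medskip

Every regular $K$-contact manifold has such an action. So, up to stabilization, symplectic geometry imposes no restriction beyond these two topological ones. For a large class of manifolds the action need not be given in advance. This class includes all simply-connected connected sums of products of two spheres (Theorem \ref{spheres}). For instance, $(S^3\times S^6)\#\,r(S^4\times S^5)$ is $K$-contact and not Sasakian for infinitely many $r$.

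The proof removes the singularity of Eliashberg and Murphy by replacing the normal discs of a symplectic hypersurface with Milnor fibres of a plane curve singularity. The new genus makes the overtwisted link fillable. The operation changes the smooth structure and the Pontryagin classes of the orbit space, but we show that its normal invariant depends only on the line bundle of $e$. This line bundle is trivial on $M$, so only a stabilization remains visible there.

Several ingredients have precedents. The hypersurfaces are obtained by the methods of Donaldson, Auroux and Mohsen \cite{Do,Au,Mo}. Versions for manifolds with contact boundary are in \cite{Pr,Gi}, and four dimensional caps containing a Donaldson hypersurface are studied in \cite{LM}. Filling a contact manifold by a fibration over a surface of positive genus is the idea behind spinal open books, c.f. \cite{BV}. The map (\ref{petrie}) is due to Petrie, c.f. \cite{MP}. Stable surgery was applied to fillings in \cite{BCS}, and circle bundles over connected sums were computed in \cite{Du}.

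We have no bound on $r$, and we do not decide whether one can take $r=0$. Nor do we prove that a stabilization of the given orbit space is symplectic, since the circle action changes in the construction.

The paper is arranged as follows. Sections \ref{rev1} and \ref{rev2} recall the geometry and topology that we use. Section \ref{hyp} constructs symplectic hypersurfaces in caps, and Section \ref{fill} uses them to fill overtwisted spheres. Section \ref{stable} proves the main theorem. Section \ref{ex} gives the applications.

\section{Review of contact and symplectic geometry}\label{rev1}

A $K$-contact structure is {\bf regular} if its Reeb field generates a free circle action. By \cite{BW}, the closed regular $K$-contact manifolds are the circle bundles over closed symplectic manifolds $(X,\omega)$ whose Euler class is a non-zero multiple of $[\omega]$. The basic cohomology is then $H^*(X,\R)$. We refer to \cite{BG} for background.

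A Hermitian line bundle $L$ {\bf prequantizes} $\omega$ if it is given a unitary connection of curvature $-i\omega$.

\begin{definition}
A {\bf cap} is a compact symplectic manifold $(V,\omega)$ with a prequantization $L$ and a unit section $\sigma$ of $L$ near $\partial V$, such that $\nabla\sigma=-i\lambda\sigma$ and the Liouville field of $\lambda$ points into $V$.
\end{definition}

\begin{example}\label{disc}
Let $L$ prequantize a closed symplectic manifold $(\Sigma,\omega_\Sigma)$. On its total space let $\rho=|v|^2/2$, and let $\vartheta$ be the connection form, so that $d\vartheta=-\omega_\Sigma$. The disc bundle $N=\{\rho\le 1/2\}$, with the form $\omega_\Sigma+d(\rho\vartheta)$, is a cap. Here $\sigma$ is the tautological unit section and $\lambda=(\rho-1)\vartheta$.
\end{example}

Suppose that the boundary of a cap $V$ is contactomorphic to the convex end of a Liouville cobordism $W$. After shrinking the Liouville form of $W$ and inserting a piece of the symplectization, $V\cup W$ is again a cap. The line bundle is extended trivially, with connection $d-i\lambda$. In the same way one can prescribe the contact form on the boundary of a cap up to a constant factor, which we suppress.

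\begin{theorem}[{\cite[Thm. 1.1]{EM}}]\label{EM}
Let $W$ be a compact connected almost complex cobordism of dimension $2n\geq4$ between non-empty contact manifolds $\partial_-W$ and $\partial_+W$. Assume that a component of $\partial_-W$ is overtwisted. If $n=2$, assume the same of $\partial_+W$. Then $W$ is a Liouville cobordism from $\partial_-W$ to $\partial_+W$, with almost complex structure homotopic to the given one relative to the boundary.
\end{theorem}

Let $L$ prequantize $(V,\omega)$, and let $J$ be a compatible almost complex structure. For sections of $L^k$, all norms and distances are taken in the metric $k\omega(\cdot,J\cdot)$. A sequence of sections $s=s_k$ is {\bf asymptotically holomorphic} with constant $C$ if
\[
|s|,\ |\nabla s|,\ |\nabla^2s|\le C,\qquad |\db s|,\ |\nabla\db s|\le Ck^{-1/2}.
\]
It is {\bf $\eta$-transverse along} a submanifold $S$ if $\nabla s|_{TS}$ has a right inverse of norm at most $1/\eta$ at every point of $S$ where $|s|<\eta$.

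\begin{theorem}[\cite{Do,Au,Mo}]\label{DAM}
Let $S$ be a compact submanifold of the interior of $V$, let $s$ be asymptotically holomorphic, and let $\varepsilon>0$. Then there are $\eta>0$ and an asymptotically holomorphic sequence $s''$ with constant $\varepsilon$ such that $s+s''$ is $\eta$-transverse along $S$ for all large $k$.
\end{theorem}

The perturbation is a sum of sections concentrated near points of $S$. In particular $S$ may be a compact domain, as in \cite{Pr}. We also use Donaldson's criterion. If $|\db s|<|\partial s|$ on $s^{-1}(0)$, then $s^{-1}(0)$ is a symplectic submanifold and is {\bf positively cut out}, that is, $\nabla s$ is an orientation preserving isomorphism on its symplectic normal bundle.

\section{Review of normal bordism}\label{rev2}

A map is $r$-connected if it is bijective on $\pi_i$ for $i<r$ and surjective on $\pi_r$. Fix a finite connected complex $B$ and a Hermitian line bundle $L$ on it. Put $e=c_1(L)$, and let $\hat B$ be the circle bundle of $L$.

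Let $E$ be a stable complex vector bundle on $B$. An {\bf $E$-manifold} is a compact manifold $X$ with a map $f:X\to B$ and a stable real isomorphism $TX\cong f^*E$. We write $\Omega_d(B;E)$ for the bordism groups. By surgery in the interior, an $E$-manifold of dimension $2n$ can be changed so that $f$ is $n$-connected \cite[Ch. 1]{W1}. An $E$-manifold is {\bf symplectic} if it has a symplectic form prequantized by $f^*L$ for which the stable isomorphism is homotopic to a complex linear one.

Passing to the zero set of a generic section of $L$ defines a homomorphism $\Delta:\Omega_d(B;E)\to\Omega_{d-2}(B;E-L)$.

\begin{lemma}\label{exact}
If $\Sigma$ represents $\Delta a$, then $a$ is represented by $W\cup N$, where $N$ is the disc bundle of $L$ over $\Sigma$ and the tautological lift $\partial N\to\hat B$ extends over $W$.
\end{lemma}

\begin{proof}
Let $X$ represent $a$, with zero set $\Sigma_1$, and let $Q$ be a bordism from $\Sigma_1$ to $\Sigma$. Attach the disc bundle of $L$ over $Q$ to $X\times[0,1]$ along a tubular neighbourhood of $\Sigma_1\times\{1\}$. The new end of this bordism has the required form.
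\end{proof}

For $g\geq1$ and a Hermitian line bundle $H$, consider the proper fibre map
\begin{equation}\label{petrie}
\varphi:H^2\oplus H^{2g+1}\to H\oplus H^{4g+2},\qquad (x,y)\mapsto(\bar x^gy,\ x^{2g+1}+y^2).
\end{equation}
The cusp $\mathcal C=\{x^{2g+1}+y^2=0\}$ is parametrized by $(x,y)=(-z^2,z^{2g+1})$, and on it $\bar x^gy=\pm|z|^{4g}z$. Hence $\varphi$ has degree one.

Take $H=L^k$. For an $E$-manifold $X$, the preimage under $\varphi$ of a generic section over $X$ is an $E'$-manifold, where
\[
E'=E+H^2+H^{2g+1}-H-H^{4g+2}.
\]
This defines a homomorphism $\Phi_{k,g}:\Omega_*(B;E)\to\Omega_*(B;E')$. We may also replace $E$ by $E+2(\bar L-L)$, which does not change the underlying oriented real bundle. A {\bf modification} is a finite composition of operations of these two kinds. Modifications commute with $\Delta$ and preserve the fundamental class in $H_*(B)$.

Next, let $W$ be a compact connected $2n$-manifold with a stable complex structure which is induced along $\partial W$ by a complex structure on $TW|_{\partial W}$. The stable structure is represented by a complex bundle of rank $n$ that equals $TW$ along $\partial W$. The {\bf defect} $d(W)$ is the Euler number of $TW$ minus the top Chern number of this bundle. Both numbers are taken relative to the same non-vanishing section over $\partial W$.

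\begin{lemma}\label{defect}
The defect is even and is additive under gluing. It vanishes if and only if the complex structure extends over $W$ so as to induce the given stable structure. Connected sum with $S^n\times S^n$, framed as a boundary, adds $2(-1)^n$ to it.
\end{lemma}

This is standard. The fibre of $BU(n)\to BU\times_{BSO}BSO(2n)$ is $(2n-2)$-connected with $\pi_{2n-1}\cong\pi_{2n}(SO/SO(2n))\cong\Z$, and the only obstruction is $d(W)/2$.

Finally we recall two facts about a simply-connected manifold $W$ of dimension $2n+2\geq8$. First, any map into $W$ from a simply-connected finite complex of dimension at most $n+1$ is homotopic to a homotopy equivalence onto a compact domain with simply-connected boundary \cite{W3}. For a wedge of $(n+1)$-spheres this domain is a handlebody, that is, a ball with $(n+1)$-handles attached. The second fact concerns such handlebodies.

\begin{lemma}[\cite{W2,KM}]\label{handle}
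Let $\Pi$ be a framed handlebody whose quadratic form is the sum of a zero form of rank $r$ and a non-singular form of class $\theta\in L_{2n+2}(\Z)$. Then $\partial\Pi\cong\Sigma_\theta\#\,r(S^n\times S^{n+1})$, where $\Sigma_\theta$ is the image of $\theta$ in the finite group $bP_{2n+2}$.
\end{lemma}

\section{Symplectic hypersurfaces in caps}\label{hyp}

\begin{theorem}\label{hat}
Let $V$ be a cap of dimension $2m$ with boundary $(Y,\alpha)$. Let $h:Y\to\C$ have $0$ as a regular value. Assume that $\Gamma=h^{-1}(0)$ is a contact submanifold tangent to the Reeb field, and that $dh$ preserves the orientation of its symplectic normal bundle. Then the following hold for all large $k$.
\begin{itemize}
\item[a)] There is a section $s$ of $L^k$ which is a positive multiple of $h\sigma^k$ near $Y$, and whose zero set $D$ is symplectic and positively cut out.
\item[b)] If $h=1$, then $V$ is obtained from a tubular neighbourhood of $D$ by attaching handles of index at least $m$.
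\end{itemize}
\end{theorem}

\begin{proof}
After rescaling $\alpha$, write a collar as $[-\delta,\delta]\times Y$, with $\lambda=(1+r)\alpha$ and $\partial V=\{r=-\delta\}$. Extend $h$ independently of $r$, and let $\xi=\ker\alpha$. Choose $J$ on the collar so that it preserves $\xi$ and $\xi\cap T\Gamma$, sends the Liouville field to the Reeb field, and makes $dh$ complex linear along $[-\delta,\delta]\times\Gamma$. Then $\theta=dr+i\lambda$ has type $(1,0)$. Put $b=e^{-kr}\sigma^k$ and $h_k=\sqrt k\,h$. With $C$ denoting constants independent of $k$, we have
\[
\nabla b=-k\theta\, b,\qquad \db b=0,\qquad |dh_k|\le C,\qquad |\db h_k|\le Ck^{-1/2}|h_k|.
\]

Apply Theorem \ref{DAM} three times, with successively smaller perturbations. We get an asymptotically holomorphic $s'$ which is $2\eta$-transverse along the complement of $\{r<-\delta/2\}$, along $\{0\}\times Y$, and along $\{0\}\times\Gamma$.

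The band $\{|r|\le k^{-3/4}\}$ has width $O(k^{-1/4})$. The Reeb direction contributes at most one to the rank of $\nabla s'$. So the bound on $\nabla^2s'$ gives, in the band,
\begin{equation}\label{t1}
|s'|\geq\eta\quad\text{or}\quad \big|\nabla s'|_\xi\big|\geq\eta .
\end{equation}
Similarly, at distance $o(1)$ from $\{0\}\times\Gamma$,
\begin{equation}\label{t2}
|s'|\geq\eta\quad\text{or}\quad \big|\nabla s'|_{\xi\cap\ker dh}\big|\geq\eta .
\end{equation}

Let $\chi_1(r)$ equal $1$ for $r\le\delta/2$ and vanish near $r=\delta$ and off the collar. Let $\chi_2$ vanish near $\partial V$ and equal $1$ outside $\{r<-\delta/2\}$. Define
\[
s=\chi_1h_kb+\chi_2s'.
\]

{\bf Step 1.} We prove a). On the inner side of the band, $s-s'$ decays faster than any power of $k$ in $C^2$, so Donaldson's criterion holds there. On the side facing $\partial V$, the function $s/b-h_k$ decays in the same way. At a zero of $s$ in that region, $|\partial h_k|$ is bounded below and $|\db h_k|$ tends to zero, so the criterion holds again.

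At a zero of $s$ in the band we have $h_kb=-s'$. Therefore
\[
\nabla s=b\,dh_k+k\,s'\theta+\nabla s',\qquad |\db s|\le Ck^{-1/2}.
\]
It suffices to show that $|\nabla s|\geq\eta/2$ there. Suppose not. Evaluating on the unit vector in the direction $\partial_r$ gives $\sqrt k\,|s'|\le C$. Restricting to $\xi$ and using (\ref{t1}) then gives $|b|\geq1/C$. Hence $|h_k|=|s'|/|b|\le Ck^{-1/2}$, and the point lies at distance $o(1)$ from $\{0\}\times\Gamma$. But $\nabla s=\nabla s'$ on $\xi\cap\ker dh$, which contradicts (\ref{t2}).

{\bf Step 2.} Let $h=1$, and put $F=-\log|s|$ on $V\setminus D$. This function is constant on $\partial V$, increases inwards there, and has no critical point with $r\le-k^{-3/4}$. Everywhere else $\db s$ and $\nabla\db s$ are $O(k^{-1/2})$.

At a critical point $|\partial s|=|\db s|$, so $|\nabla s|=O(k^{-1/2})$. We claim that $|s|\geq\eta/2$ there. Off the band this follows from the transversality of $s'$. In the band, $\nabla s=\nabla s'$ on $\xi$, so $|s'|\geq\eta$ by (\ref{t1}). Evaluating $\nabla s$ in the direction $\partial_r$ gives $\sqrt k\,|h_kb|\le C$, and the claim follows.

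Since $d(\nabla s/s)=-ik\omega$, we have
\[
-d(dF\circ J)=k\omega+2\,d\,\mathrm{Im}(\db s/s).
\]
The last term is $O(k^{-1/2})$ at critical points. Thus $F$ is strictly plurisubharmonic near its critical set, which is compact. A small perturbation makes $F$ a Morse function with indices at most $m$. The function $-F$ gives the handle decomposition in b).
\end{proof}

\section{Filling overtwisted spheres}\label{fill}

Let $n\geq2$, and let $\chi$ be a cut-off function equal to $1$ near $0$ and to $0$ near $1$. For $u$ in a small ball $U\subset\C^2$ put
\[
P_u=\{z\in\C^n\ :\ |z|\le1,\ \ z_1^3+z_2^2+\dots+z_n^2+\chi(|z|)(u_1z_1+u_2)=0\}.
\]
All the $P_u$ coincide near their common boundary $\Gamma$. Off the discriminant $\mathfrak D=\{4u_1^3+27u_2^2=0\}$, the standard Liouville form $\lambda_0$ makes $P_u$ a Liouville domain, the $A_2$ Milnor fibre. The group $\pi_1(U\setminus\mathfrak D)$ is the braid group on three strands. Its generators $\gamma_1,\gamma_2$ act by the Dehn twists $\tau_1,\tau_2$ along two Lagrangian spheres meeting once \cite[\S6]{KS}.

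For a compact oriented surface $S$ and a generic map $\psi:S\to U$, let
\[
P_\psi=\{(w,z)\ :\ z\in P_{\psi(w)}\}\subset S\times\C^n,
\]
with corners rounded. The defining equation gives an isomorphism
\begin{equation}\label{frame}
TP_\psi\oplus\C\cong TS\oplus\C^n .
\end{equation}

On the unit disc $\D$ choose $\psi_0$ with boundary loop $\gamma_1\gamma_2^{-1}$, depending only on $\arg w$ near $\partial\D$. We take it to meet $\mathfrak D$ transversally at two non-zero points, and to be holomorphic near one of them and antiholomorphic near the other. Set $R=P_{\psi_0}$ and $Y=\partial R$. The manifold $R$ is framed by (\ref{frame}).

Let $\beta=\frac K2|w|^2\,d\arg w$, with $K$ so large that $\lambda_0+C\beta$ is a contact form on $Y$ for all $C\geq1$. We use the form $\alpha=\lambda_0+\beta$. The function $h=w$ satisfies the hypotheses of Theorem \ref{hat}, because $\alpha$ is the product form $\alpha_\Gamma+\beta$ near $\Gamma\times\{0\}$.

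\begin{lemma}\label{hole}
The contact manifold $Y$ is overtwisted. The manifold $R$ is a ball, and $d(R)=2(-1)^n$.
\end{lemma}

\begin{proof}
The contact structure is supported by an open book with monodromy $\tau_1\tau_2^{-1}$. This is a negative stabilization, so it is overtwisted. The fact is classical in dimension three, and is \cite[Thm. 1.1]{CMP} in higher dimensions. The manifold $R$ is obtained from $P_u\times\D$ by attaching two $n$-handles along the two spheres. These cancel the two $(n-1)$-handles, so $R$ is a ball.

Away from the two critical points of $R\to\D$, the framing is induced by a complex structure on $T^v\oplus T\D$, where $T^v$ is the vertical tangent bundle. This structure extends over the point where $\psi_0$ is holomorphic. Near each critical point, measure Euler and Chern numbers relative to the gradient of $\mathrm{Re}\,w$. The Euler number is $(-1)^n$ at both points. The Chern number is therefore $(-1)^n$ at the holomorphic point. At the other point the bundle $T^v\oplus\C$ and its stable trivialization are the same, but the orientation of $R$ is reversed. So the Chern number there is $-(-1)^n$.
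\end{proof}

\begin{lemma}\label{genus}
Let $S$ be obtained from $\D$ by replacing a small disc about $0$ with a connected surface of positive genus. Let $p:S\to\D$ send the new part to that disc and be the identity elsewhere. Let $\beta_S$ be a Liouville form on $S$ which equals $\beta$ outside the new part. Then $(\partial P_{\psi_0p},\lambda_0+\beta_S)$ has a Liouville filling $Z=P_\psi$ with the following properties.
\begin{itemize}
\item[a)] The pair $(Z,\partial Z)$ is $(n-1)$-connected.
\item[b)] The isomorphism (\ref{frame}) for $Z$ is complex linear up to homotopy.
\item[c)] $Z$ is bordant to $P_{\psi_0p}$ relative to the boundary, compatibly with (\ref{frame}).
\end{itemize}
\end{lemma}

\begin{proof}
The braids $\gamma_1$ and $\gamma_2$ are conjugate, so $\gamma_1\gamma_2^{-1}$ is a commutator. Hence there is a map $\psi:S\to U\setminus\mathfrak D$ which equals $\psi_0$ near $\partial S$. Then $Z=P_\psi$ is a bundle over $S$ with symplectic fibres, trivial near the boundary of the fibres. By Thurston's argument, $\lambda_0+C\beta_S$ is a Liouville form on $Z$ for large $C$. These forms are contact on $\partial Z$ for all $C\geq1$, so Gray's theorem shows that $Z$ is a filling.

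The fibre has handles of index at most $n-1$ and $S$ has handles of index at most $1$, which gives a). The fibres are positively cut out in $\C^n$, which gives b). A generic homotopy from $\psi$ to $\psi_0p$ in the ball $U$, fixed near $\partial S$, gives c).
\end{proof}

\begin{proposition}\label{close}
Let $\hat V$ be a closed connected $E$-manifold of dimension $2n\geq4$. Let $V$ be the complement of finitely many copies of $R$, on which $f$ is constant and the $E$-structure is the framing (\ref{frame}). Suppose that $V$ is a symplectic $E$-manifold and a cap, that its boundary components are copies of $(Y,\alpha)$, and that $\sigma$ is constant. Suppose also that $V\to B$ is $n$-connected. Then for some $k$ and $g$ the class $\Phi_{k,g}[\hat V]$ is represented by a closed symplectic $E'$-manifold $X$ such that $X\to B$ is $n$-connected.
\end{proposition}

\begin{proof}
Apply Theorem \ref{hat} with $h=w$. We get a section $s$ of $H=L^k$ whose zero set $D$ is a cap bounded by copies of $\Gamma$. Apply the theorem again to $D$, with $h=1$. For a large $g$ we get a section $t$ of $H^{4g+2}$ over $D$, with zero set $A$. After multiplying by a positive function, $t=\sigma^{k(4g+2)}$ near $\partial D$. Choose $J$ on $D$ so that $|\db t|<|\partial t|$ along $A$.

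{\bf Step 1.} We construct a symplectic manifold $V'$. On the total space of $H|_D$ let $\rho=|v|^2/2$, and let $\vartheta$ be the connection form. Consider the symplectic form $\omega_D+d(\rho\vartheta)$ near the zero section. Over a collar of $\partial D$, where the primitive of $\omega_D$ is $e^r\alpha_\Gamma$, it has the primitive
\[
(1-k\rho)e^r\alpha_\Gamma+\rho\,d\arg v .
\]
This equals $e^{r'}(\alpha_\Gamma+\beta)$ under the substitution $e^{r'}=(1-k\rho)e^r$, $v=\sqrt K e^{r'/2}w$. By the relative symplectic neighbourhood theorem, this identification extends to one of $\{\rho\le3\delta\}$ with a neighbourhood of $D$ in $V$, for some $\delta>0$. We may deform $s$ so that $s=v$ on this neighbourhood and $|s|^2/2>3\delta$ outside it.

On $\mathcal E=H^2\oplus H^{2g+1}$ put $\mu=|x|^2+\frac{2g+1}2|y|^2$. Let $\lambda'$ be the sum of the forms $\rho\vartheta$ of the two summands. Over $D$, the form $\omega_D+d\lambda'$ has horizontal part $(1-k\mu)\omega_D$. So for $\mu\le3\delta$ it is symplectic and compatible with $J\oplus i$.

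Let $q=\kappa(\mu)\bar x^gy$. We choose $\kappa>0$ so that, on the cusp $\mathcal C$, the function $|q|^2/2$ increases with $\mu$ and equals $\mu$ for $\mu\geq\delta$. The parametrization of $\mathcal C$ shows that
\begin{equation}\label{match}
\lambda'=q^*(\rho\vartheta)\quad\text{on }\mathcal C\cap\{\mu\geq\delta\}.
\end{equation}
Let $\chi_0(\mu)$ equal $1$ for $\mu\le\delta$ and $0$ for $\mu\geq2\delta$. For small $\varepsilon>0$ define
\[
G=\{x^{2g+1}+y^2=\varepsilon\chi_0(\mu)\,t,\ \ \mu\le3\delta\}\subset\mathcal E|_D .
\]

We claim that $G$ is symplectic and positively cut out. Where $\mu\geq\delta$, it is $C^1$-close to the bundle of cusps, which is almost complex. Where $\mu\le\delta$, suppose that Donaldson's criterion fails at a sequence of points as $\varepsilon\to0$. At these points $|\partial t|\le|\db t|$, and the vertical derivative of $x^{2g+1}+y^2$ is $O(\varepsilon)$. Then $(x,y)\to0$ and $|x^{2g+1}+y^2|=o(\varepsilon)$, so $t\to0$. A limit point lies on $A$ and contradicts the choice of $J$.

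Extend $t$ over the neighbourhood of $D$ by pullback, and cut it off further out. Let
\begin{equation}\label{Vprime}
V'=\{q=s,\ \ x^{2g+1}+y^2=\varepsilon\chi_0(\mu)\,t\}\subset\mathcal E,
\end{equation}
with projection $\pi:V'\to V$. Then $V'$ is the union of $G$ and $V\setminus\{\rho\le2\delta\}$, glued by $q$ along $2\delta<\mu\le3\delta$. By (\ref{match}), the form $\zeta=\lambda'-q^*(\rho\vartheta)$ on $G$ extends by zero to $V'$. The form $\pi^*\omega+d\zeta$ is symplectic, and is prequantized by $\pi^*L$ with the connection $\pi^*\nabla-i\zeta$.

{\bf Step 2.} We fill the boundary. Over the collar of $\partial D$ the fibre of $G$ is a fixed symplectic surface $S_0\subset\C^2$ of genus $g$ with one boundary component. The primitive there is $(1-k\mu)e^r\alpha_\Gamma+\lambda_0|_{S_0}$. By a small isotopy we take $\{(1-k\mu)e^r=1\}$ as the boundary of $G$. This changes nothing where $\mu\geq2\delta$.

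Each boundary component of $V'$ is then concave, and is a contact manifold as in Lemma \ref{genus}, with $S_0$ as the new part of $S$. Glue in a copy of $Z$ along each of them. The result is a closed symplectic manifold $X$. We extend the map to $B$ as a constant on each $Z$, so that $f^*L$ prequantizes $X$.

The equations (\ref{Vprime}) extend over each $R$, where they involve only the coordinate $w$ and cut out $P_{\psi_0p}$. They are properly homotopic to the equations defining $\Phi_{k,g}$. By Lemma \ref{genus} c), $X$ is an $E'$-manifold representing $\Phi_{k,g}[\hat V]$.

{\bf Step 3.} We check that the $E'$-structure is complex linear up to homotopy. On $V'$ it comes from the differential of (\ref{Vprime}), which is a surjection $TV\oplus\mathcal E\to H\oplus H^{4g+2}$. The second equation is positively cut out. Its kernel is $TG\oplus H$ near $D$ and $TV\oplus T\mathcal C$ away from $D$. On this kernel the first equation has differential $ds-dq$.

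Near $D$ the map $ds$ is the projection to $H$. Away from $D$ the map $dq:T\mathcal C\to H$ is an orientation preserving isomorphism of plane bundles, so we may treat it as complex linear. Both statements hold where the two regions overlap. Deform $ds-dq$ linearly, through surjections, to the map which is $ds$ near $D$, is $-dq$ away from $D$, and is a convex combination of these on the overlap. This map is complex linear, and its kernel is the symplectic tangent bundle of $V'$.

Near $\partial V'$ the deformation involves only the surface $S$. By Lemma \ref{genus} b) it extends over $Z$.

{\bf Step 4.} We prove the connectivity. Over a small tubular neighbourhood of $A$, the space $G$ is a bundle over $A$ whose fibre is a contractible Milnor tube. Over $D\setminus A$ it is a bundle with connected fibre $S_0$. By Theorem \ref{hat} b), $D$ is obtained from the neighbourhood of $A$ by attaching cells of dimension $i\geq n-1$. Over such a cell, the projection $G\to D$ replaces the join $S^{i-1}*S_0$ with the disc $D^i$. This join is $i$-connected. By induction on the cells, $G\to D$ is $n$-connected.

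It follows that $V'\to V$, and hence $V'\to B$, is $n$-connected. By Lemma \ref{genus} a), $V'\to X$ is surjective on $\pi_i$ for $i\le n-1$. Therefore $X\to B$ is $n$-connected.
\end{proof}

\section{Stable existence theorem for $K$-contact manifolds}\label{stable}

\begin{theorem}\label{bordism}
Let $n\geq1$, and let $a\in\Omega_{2n}(B;E)$ satisfy $\langle e^n,a\rangle>0$. Then some modification of $a$ is represented by a closed symplectic manifold whose map to $B$ is $n$-connected.
\end{theorem}

\begin{proof}
We use induction on $n$. For $n=1$, represent $a$ by a connected surface which is surjective on $\pi_1$. Replacing $E$ by $E+2(\bar L-L)$ increases the defect by $4\langle e,a\rangle$. We make the defect non-negative in this way, and then zero by connected sums with tori. Any area form of total area $2\pi\langle e,a\rangle$ will do.

Let $n\geq2$. Apply the inductive hypothesis to $\Delta a$, and apply the resulting modification to $a$. We may then assume that $\Delta a$ is represented by a symplectic $(E-L)$-manifold $\Sigma$ for which $\Sigma\to B$ is $(n-1)$-connected. By Lemma \ref{exact}, $a$ is represented by $W\cup N$, where $N$ is the cap of Example \ref{disc} and $W$ maps to $\hat B$. By surgery in the interior we make $W\to\hat B$ $n$-connected.

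Remove $\nu\geq1$ balls from $W$ and identify them with $R$. We may assume that the map to $\hat B$ is constant on these balls and that their framing is that of $R$. By Lemma \ref{hole}, each removal changes the defect by $-2(-1)^n$. Connected sum with $S^n\times S^n$ changes it by $2(-1)^n$, and preserves both the bordism class and the connectivity. So we can make the defect zero. For $n\geq3$, Lemma \ref{defect} and Theorem \ref{EM} now turn the complement $W'$ of the balls into a Liouville cobordism from $\nu$ copies of $Y$ to $\partial N$.

For $n=2$ we first enlarge $N$. In a Darboux ball of $\partial N$, take a Legendrian unknot which has been stabilized once positively and once negatively. Contact $(+1)$-surgery on it gives an overtwisted manifold \cite{Oz}, and there is a Weinstein cobordism $Q$ from that manifold to $\partial N$ \cite{DG}. The knot lies in a ball and has rotation number zero. Hence the map to $\hat B$ and the complex linear $E$-structure extend over $Q$. Replace $N$ by $N\cup Q$ and $W$ by $W\cup(-Q)$, and proceed as above. Since $Q$ consists of one $2$-handle, $W'\cup Q\to\hat B$ is $2$-connected whenever $W'\to\hat B$ is. We now include $Q$ in $W'$.

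In either case we obtain a cap $V=W'\cup N$. The homotopy pushout of $\hat B\leftarrow\partial N\to\Sigma$ maps to $B$. The homotopy fibre of this map is the join of $S^1$ with the homotopy fibre of $\Sigma\to B$, which is an $n$-connected space. Since $W'\to\hat B$ is $n$-connected, so is $V\to B$. Proposition \ref{close} completes the induction.
\end{proof}

\begin{corollary}\label{normal}
Let $X_0$ be a closed connected stably almost complex $2n$-manifold, and let $L$ be a line bundle on it with $c_1(L)^n>0$. Then there are a closed symplectic manifold $X$ and an $n$-connected degree one normal map $f:X\to X_0$ with the following properties.
\begin{itemize}
\item[a)] The bundle $f^*L$ prequantizes $X$.
\item[b)] In complex $K$-theory, $TX-f^*TX_0$ is an integral combination of powers of $f^*L$.
\item[c)] The normal invariant $X_0\to G/O$ factors, up to homotopy, through a classifying map $X_0\to\CP^N$ of $L$, with $N$ large.
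\end{itemize}
\end{corollary}

\begin{proof}
Apply Theorem \ref{bordism} with $B=X_0$ and $E=TX_0$ to the class of the identity. A modification of this class is the transverse preimage of the zero section under a direct sum of maps (\ref{petrie}). By definition, its normal invariant classifies this fibre homotopy equivalence. That equivalence is pulled back from $\CP^N$.
\end{proof}

We now show that a normal invariant of this kind disappears on the circle bundle.

\begin{proposition}\label{upstairs}
For each $n\geq3$ there is an integer $j\geq1$ with the following property. Let $X_0$ be a closed oriented $2n$-manifold, and let $L$ be a line bundle on it whose circle bundle $M$ is simply-connected. Let $f:X\to X_0$ be an $n$-connected degree one normal map whose normal invariant factors through a classifying map of $L^j$. Then
\[
f^*M\cong M\#\,r(S^n\times S^{n+1}),\qquad r=b_n(X)-b_n(X_0).
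\]
Under this diffeomorphism, $f^*M\to M$ induces the natural inclusion in cohomology.
\end{proposition}

\begin{proof}
Let $N$ be the disc bundle of $L$, and put $N'=f^*N$ and $M'=f^*M$. Write the normal invariant of $f$ as $\eta\circ c$, where $c$ classifies $L^j$ and $\eta:\CP^N\to G/O$ is a based map. Let $\tilde c:N/M\to\CP^N$ classify $j$ times the Thom class. As a map on $N$, it is homotopic to the composite of the projection with $c$.

Restrict this homotopy to $M$. It gives a normal bordism $W\to M\times[0,1]$ from $M'\to M$ to the identity. The union $\hat W=N'\cup W$ has a normal map to $N$ which is a diffeomorphism on the boundary, with normal invariant $\eta\circ\tilde c$. Let $\theta\in L_{2n+2}(\Z)$ be its surgery obstruction.

{\bf Step 1.} We choose $j$ so that $\Sigma_\theta$ is the standard sphere. If $n$ is odd, then
\[
8\theta=\big\langle \mathcal L(TN)\,\tilde c^{\,*}(\mathcal L(\xi)-1),[N,M]\big\rangle ,
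\]
where $\mathcal L$ is the Hirzebruch class and $\xi$ is a vector bundle on $\CP^N$. The denominators in this expression are bounded in terms of $n$, while $\tilde c^{\,*}$ is divisible by $j$ on reduced integral cohomology. So $\theta$ is divisible by $|bP_{2n+2}|$ for a suitable $j$ depending only on $n$.

If $n$ is even, Sullivan's formula \cite[Ch. 13B]{W1} expresses $\theta$ linearly in terms of pullbacks under $\eta\circ\tilde c$ of mod $2$ classes of positive degree. These pullbacks vanish when $j$ is even.

{\bf Step 2.} Make $W\to M$ $(n+1)$-connected by surgery in the interior, and write $K_i$ for the homology kernels. We have $K_n(X)\cong\Z^r$, and $K_i(X)=0$ for $i\neq n$. By the Gysin sequence, $K_n(M')\to K_n(N')$ is an isomorphism and $K_{n+1}(M')\cong\Z^r$.

The map $M'\to M$ is $n$-connected, so the pair $(W,M')$ is $n$-connected. By duality, $K_i(W)\cong H_i(W,M)$ vanishes for $i\ne n+1$ and is free for $i=n+1$. Represent a basis by a wedge of spheres that are null-homotopic in $M$, and thicken it to a framed handlebody $\Pi\subset W$. Join $\Pi$ to $M$ by an arc. The complement is a simply-connected $h$-cobordism, so $M'\cong M\#\partial\Pi$. The assertion about cohomology holds because $\Pi\to M$ is null-homotopic.

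The Mayer--Vietoris sequence for the kernels shows that $\hat W\to N$ is $(n+1)$-connected, and gives an exact sequence
\[
0\to K_{n+1}(M')\to K_{n+1}(W)\to K_{n+1}(\hat W)\to0 .
\]
The last map preserves intersections and self-intersections. The quadratic form on $K_{n+1}(\hat W)$ is non-singular and represents $\theta$. Hence the form of $\Pi$ is the sum of this form and a zero form of rank $r$. Lemma \ref{handle} and Step 1 finish the proof.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{main}
Let $M$ be a closed simply-connected manifold of dimension $2n+1\geq7$ with a free circle action. Assume that the orbit space $X_0$ is stably almost complex and that the Euler class satisfies $e^n\ne0$. Then $M\#\,r(S^n\times S^{n+1})$ has a regular $K$-contact structure for infinitely many $r$. These structures can be chosen so that
\begin{itemize}
\item[a)] their Chern classes are the pullbacks of those of $X_0$;
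\item[b)] they have the Hard Lefschetz property if and only if the maps $e^{n-i}:H^i(X_0,\R)\to H^{2n-i}(X_0,\R)$ are isomorphisms for all $i<n$.
\end{itemize}
\end{theorem}

\begin{proof}
Conjugating a trivial summand of the stable tangent bundle reverses the orientation and preserves the Chern classes. So we may assume that $e^n>0$. Let $L$ be the line bundle of the action, and apply Corollary \ref{normal} to $L^j$, with $j$ as in Proposition \ref{upstairs}. The class of the symplectic form on $X$ is a positive multiple of $f^*e$. Hence $f^*M$ is a regular $K$-contact manifold. By Proposition \ref{upstairs} it is a stabilization of $M$.

Replacing $X_0$ with $X_0\#\,m(S^n\times S^n)$ stabilizes $M$ exactly $2m$ times, by the same proposition with trivial normal invariant. Thus $r$ can be made arbitrarily large.

Part a) follows from Corollary \ref{normal} b), since $L$ is trivial on $M$. The map $f^*$ is an isomorphism in all degrees other than $n$. So the transverse Lefschetz maps are those of $(X_0,e)$, and b) follows from Lin's theorem \cite[\S4]{Lin}.
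\end{proof}

\begin{corollary}
Let $M$ be a closed simply-connected manifold of dimension $2n+1\geq7$. The following are equivalent.
\begin{itemize}
\item[1)] Some stabilization of $M$ has a regular $K$-contact structure.
\item[2)] Some stabilization of $M$ has a free circle action with stably almost complex orbit space and $e^n\neq0$.
\end{itemize}
\end{corollary}

\section{Simply-connected $K$-contact manifolds of prescribed diffeomorphism type}\label{ex}

Let $n\geq3$, and let $K$ be a simply-connected finite complex of dimension at most $n$. Let $M_K$ be the boundary of a regular neighbourhood of $K$ in $\R^{2n+2}$. When $K$ is a wedge of spheres $S^{i}$, the manifold $M_K$ is the connected sum of the products $S^i\times S^{2n+1-i}$.

\begin{proposition}\label{action}
If $H_*(K,\Z)$ is torsion free, then some stabilization of $M_K$ has a free circle action satisfying the hypotheses of Theorem \ref{main}.
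\end{proposition}

\begin{proof}
Let $B=K\times\CP^N$ with $N$ large, and let $L$ be the hyperplane bundle. Then $\CP^n\subset B$ is an $E$-manifold for $E=(n+1)L$. By surgery, with trace $Q$ made of handles of index at most $n$, we obtain an $E$-manifold $X_0$ whose map to $B$ is $n$-connected. It is stably almost complex, and $e^n=1$ on it. Let $N'$ and $M'$ be its disc and circle bundles. The map $M'\to K$ is $n$-connected.

By duality, $H_*(X_0)$ is torsion free. The image of $e:H_{n+1}(X_0)\to H_{n-1}(X_0)$ is the direct summand $H_{n-1}(\CP^n)$. So $H_n(M')$ is free, by the Gysin sequence.

Write $\CP^{n+1}$ as the union of a ball and the disc bundle over $\CP^n$. Attach the disc bundle over $Q$ to $\CP^{n+1}\times[0,1]$ along the latter. This gives a normal bordism from the identity of $\CP^{n+1}$ to a manifold $N'\cup W$, where $W$ is framed and maps to $K$. Extend the bordism by framed surgeries in the interior of $W$ which make $W\to K$ $(n+1)$-connected.

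The pair $(W,M')$ is then $n$-connected, so $W$ is homotopy equivalent to the wedge of $K$ with some $(n+1)$-spheres. Thicken $K$ and the wedge of spheres disjointly. As in Proposition \ref{upstairs}, we get $M'\cong M_K\#\partial\Pi$ for a framed handlebody $\Pi$ carrying $H_{n+1}(W)$. Since $H_n(\partial\Pi)$ is free, the intersection form of $\Pi$ is the sum of a zero form and a unimodular form. It remains to verify the hypothesis of Lemma \ref{handle} with $\theta=0$.

Let $n$ be odd. The signature of $N'$ is that of the form $(u,v)\mapsto\langle uve,[\CP^n]\rangle$ on $H^{n-1}(B)$, which is $1$. This is also the signature of $\CP^{n+1}$, so $W$ has signature zero, as required.

Let $n$ be even, and use $\Z/2$ coefficients. The Kervaire form on $H_{n+1}(N'\cup W)$ has Arf invariant zero. It vanishes on the classes that die in the normal bordism, and it restricts to the quadratic form of $\Pi$ \cite[Ch. III]{Br}. Since $H_{n+1}(Q)=0$, it vanishes on the image $I$ of $H_{n+1}(N')$. The radical of $H_{n+1}(\Pi)$ comes from $M'=\partial N'$, so the quadratic form of $\Pi$ vanishes on it. By duality, $I^\perp$ is the image of $H_{n+1}(W)$. Hence the non-singular part of the form of $\Pi$ is $I^\perp/I$, which has Arf invariant zero.
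\end{proof}

Combining Proposition \ref{action} with Theorem \ref{main} gives an existence result in which no circle action is assumed.

\begin{theorem}\label{spheres}
If $H_*(K,\Z)$ is torsion free, then infinitely many stabilizations of $M_K$ have regular $K$-contact structures. In particular, this holds for every simply-connected connected sum of products of two spheres of odd dimension at least seven.
\end{theorem}

\begin{corollary}
Let $i$ be odd with $3\le i<n$. For infinitely many $r$, the manifold
\[
(S^i\times S^{2n+1-i})\ \#\ r(S^n\times S^{n+1})
\]
has a regular $K$-contact structure but no Sasakian structure.
\end{corollary}

\begin{proof}
Its Betti number $b_i$ equals $1$. On a compact Sasakian manifold of dimension $2n+1$, the Betti numbers of odd degree at most $n$ are even \cite[Thm. 7.4.11]{BG}.
\end{proof}

\begin{example}
Let $\Sigma$ be any homotopy $2n$-sphere, $n\geq3$. It is stably parallelizable, so $\CP^n\#\Sigma$ is stably almost complex. By Theorem \ref{main}, the total space of its Hopf bundle is a homotopy sphere with infinitely many regular $K$-contact stabilizations.

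For odd $n$, the composite $S^{2n+1}\to\CP^n\to S^{2n}$ is the Hopf element $\eta$. So this homotopy sphere represents $\eta\cdot[\Sigma]$ in the cokernel of the $J$-homomorphism. For $n=7$ and $[\Sigma]=\kappa$ we obtain a homotopy $15$-sphere which bounds no parallelizable manifold and has $K$-contact stabilizations.
\end{example}

\end{document}
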